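\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\Pp}{\mathbb P}
\newcommand{\fq}{\mathbb F_q}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ar}{\mathcal A}
\newcommand{\CC}{\mathfrak C}
\newcommand{\pp}{\mathfrak p}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title[Explicit bounds for Artin's conjecture]{Explicit bounds for
Artin's conjecture on rational points over a $p$--adic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
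Let $K$ be a finite extension of $\Q_p$ with residue field $\fq$, and
let $V$ be a projective variety defined over $K$ by forms of degrees
$d_1,\dots,d_m$ in at least $n:=1+d_1^2+\cdots+d_m^2$ variables. We
prove that $V$ has a $K$--rational point if $q\ge n^{13n^2}$. Nothing
is assumed about the singularities or the reduction of $V$, about $p$,
or about the ramification of $K$. In particular, Artin's conjecture
holds in degree $d\ge2$ for $q\ge d^{30d^4}$. This replaces the tower
of exponentials in the effective Ax--Kochen theorem by a single
exponential. The main tool is a theory of log canonical centers for
spaces of $p$--adic arcs, which attaches to a system of congruences an
absolutely irreducible $\fq$--variety whose degree is bounded
independently of the moduli.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, with ring of integers $\OO$,
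uniformizer $\pi$ and residue field $\fq$. We write $\breve K$ for the
completion of the maximal unramified extension of $K$, $W$ for its
ring of integers and $k:=\overline{\mathbb F}_q$ for its residue
field. A {\em form} is a homogeneous polynomial of positive degree in
$X:=(X_1,\dots,X_n)$.

Consider a projective complete intersection over $\fq$ of dimension
$r$ whose singular locus has dimension at most $s\le r-2$. By a
theorem of C. Hooley and N. Katz \cite{Hooley91}, its number of
$\fq$--rational points is
\begin{equation}\label{eq: HK}
|\Pp^r(\fq)|+O\big(q^{\frac{r+s+1}{2}}\big).
\end{equation}
Explicit versions of \eqref{eq: HK} are due to S. Ghorpade and G.
Lachaud \cite{GhLa02} and to G. Matera, M. P\'erez and M. Privitelli
\cite{MaPePr16}. Together with Hensel's lemma, they give explicit
conditions on $q$ under which a complete intersection over $K$ with
mildly singular reduction has a rational point.

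For arbitrary reduction, E. Artin conjectured that forms of degrees
$d_1,\dots,d_m$ in more than $d_1^2+\cdots+d_m^2$ variables always
have a nontrivial common zero over $K$. This fails for $\Q_2$
\cite{Terjanian66}, and in suitable degrees for every $K$
\cite{Alemu85}. However, J. Ax and S. Kochen \cite{AxKo65} proved it
for fixed degrees and all sufficiently large $p$. For one form of
degree $d$ over $\Q_p$, S. Brown \cite{Brown78} showed that it is
enough to have
\begin{equation}\label{eq: Brown}
p>2^{2^{2^{2^{2^{d^{11^{4d}}}}}}}.
\end{equation}
We know of no better published bound for general $d$.

Estimates of Lang--Weil type give far smaller bounds in special cases,
such as one form of degree $5$, $7$ or $11$ (see \cite{LaLe65},
\cite{Wooley08}, \cite{BeKe25}). D. R. Heath-Brown \cite{HB10a}
treated $m$ quadratic forms for $q>(2m)^m$. These results depend on
the cardinality of the residue field rather than on its
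characteristic, and in \cite{HB10b} Heath-Brown asks for a result of
this kind for systems of cubic forms. In this paper we obtain one for
all systems, with a singly exponential bound.

The proofs of \cite{AxKo65} and \cite{Brown78} transfer the problem to
$\mathbb F_p((t))$, and the geometric proofs of J. Denef
\cite{Denef16}, \cite{Denef19} use toroidalization in characteristic
zero. The proofs in the special cases above choose linear coordinates
for which the reduction has a nonsingular rational point. That method
breaks down in general, because every component of the reduction may
be multiple.

We use instead coordinates of high degree, found by counting
dimensions in the space of arcs $W[[t]]^n$. To state the geometric
result, identify $(W/\pi^\ell)^n$ with $\A^{n\ell}(k)$ by means of
Teichm\"uller digits. An {\em irreducible cylinder} of $W^n$ of
codimension $c$ is the preimage of an irreducible closed subvariety of
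codimension $c$ of some $(W/\pi^\ell)^n$. We prove the following (see
Theorem \ref{th: model}).

\begin{theorem}\label{th: model intro}
Let $n\ge2$ and $J:=n^{3n-2}$. Let $F_1,\dots,F_m\in\OO[X]$ be forms
of degrees $d_1,\dots,d_m$ and let $\ell_1,\dots,\ell_m$ be positive
integers. There is an irreducible cylinder $Z\subset W^n$, of
codimension at most $(1+\frac1n)\sum_id_i\ell_i$, such that:
\begin{enumerate}
\item $F_i(z)\equiv0\pmod{\pi^{\ell_i}}$ for all $z\in Z$ and all $i$;
\item the forms of degree $J$ over $\breve K$ which map $Z$ into $W$
constitute a free $W$--module with a basis $h_1,\dots,h_N\in K[X]$;
\item the nonzero reductions modulo $\pi$ of the vectors
$(h_1(z),\dots,h_N(z))$, $z\in Z$, are dense in an absolutely
irreducible $\fq$--variety $Y\subset\Pp^{N-1}$ of dimension $n-1$,
with $\frac12J^{n-1}<\deg Y\le J^{n-1}$.
\end{enumerate}
\end{theorem}

The lower bound on $\deg Y$ forces $Y$ to be a component of
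multiplicity one of the special fiber of a model of $\Pp^{n-1}_K$. In
residue characteristic zero, J.-L. Colliot-Th\'el\`ene \cite{CT08}
obtained absolutely irreducible components of multiplicity one for
models of hypersurfaces of low degree, without bounds, from a theorem
of J. Koll\'ar \cite{Kollar07}. What matters in Theorem \ref{th: model
intro} is that the upper bound on $\deg Y$ depends only on $n$. An
explicit estimate for $|Y(\fq)|$ then gives our main result (see
Theorem \ref{th: main}).

\begin{theorem}\label{th: main intro}
Let $n:=1+d_1^2+\cdots+d_m^2$ and assume that $q\ge n^{13n^2}$. Then
any forms over $K$ of degrees $d_1,\dots,d_m$ in at least $n$
variables have a nontrivial common zero over $K$.
\end{theorem}

For one form, \eqref{eq: Brown} may therefore be replaced by $p\ge
d^{30d^4}$. Theorem \ref{th: main intro} also covers large residue
fields of small characteristic, with any ramification, about which the
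Ax--Kochen theorem says nothing. On the other hand, in the special
cases mentioned above the known bounds are smaller than ours.

Several ideas of the proof have precedents. Log canonical thresholds
were described through codimensions of sets of arcs by M. Musta\c
t\u a \cite{Mustata02}, and by Z. Zhu \cite{Zhu17} in positive
characteristic. Lemma \ref{lemma: division} and its use to bound the
codimension of a center follow \cite[\S3]{dFEM03}. Lemma \ref{lemma:
truncation} adapts \cite[Lemma 4.3]{DeLo99}, and Lemma \ref{lemma:
fusion} uses the collision of two points familiar from the
Beilinson--Drinfeld Grassmannian. Our center is defined by analogy
with the splitting prime of \cite{AbEn05}, and the use of such centers
to produce absolutely irreducible varieties goes back to
\cite{Kollar07}. Shrinking a center with divisors of high multiplicity
is the method of \cite{AnSi95} and \cite{Helmke97}. The count of
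initial monomials in Lemma \ref{lemma: degree} is in the manner of
\cite{Okounkov96}.

Section \ref{section: notation} fixes the notation and proves three
dimension estimates for sets of arcs. Theorem \ref{th: model intro} is
proved in Section \ref{section: model}. In Section \ref{section:
points} we deduce a theorem of Chevalley--Warning type for
congruences, then Theorem \ref{th: main intro}, and finally its
consequences for hypersurfaces.

\section{Notation, conventions and preliminary results}
\label{section: notation}

Varieties over $k$ are identified with their sets of $k$--points. We
denote by $\sigma$ the Frobenius automorphism of $\breve K$ over $K$.
Its fixed field is $K$.

\subsection{Rational points}
An affine variety $V$ over $k$ of pure dimension $r$ and degree
$\delta$ satisfies
\begin{equation}\label{eq: upper bound}
|V(\fq)|\le\delta q^r
\end{equation}
(see \cite[Lemma 2.1]{CaMa06}, whose proof does not use the field of
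definition). If $V$ is defined over $\fq$ and absolutely irreducible,
$r>0$ and $q>2(r+1)\delta^2$, then \cite[Theorem 7.1]{CaMa06} gives
\begin{equation}\label{eq: CM}
\big||V(\fq)|-q^r\big|\le(\delta-1)(\delta-2)q^{r-1/2}
+5\delta^{13/3}q^{r-1}.
\end{equation}

\subsection{Digits}\label{subsec: digits}
The following facts are standard (compare \cite[Chapter II]{Serre79}).
Let $\Lambda$ be a flat $(W/\pi^\ell)$--algebra such that
$\Lambda/\pi\Lambda$ is perfect. For $y\in\Lambda/\pi\Lambda$ put
\begin{equation}\label{eq: teichmuller}
[y]:=\tilde y^{\,p^\ell},\qquad\text{where $\tilde y\in\Lambda$ is any
lift of $y^{1/p^\ell}$}.
\end{equation}
This is a well--defined multiplicative section. Each element of
$\Lambda$ is uniquely of the form $\sum_{l<\ell}[y_l]\pi^l$, and we
call the $y_l$ its {\em digits}. They are compatible with a change of
$\ell$, and homomorphisms of such algebras act digit by digit. In
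particular, elements of $W$ have digits in $k$.

A {\em perfect polynomial} is an element of a ring
$k[Y_1^{1/p^\infty},\dots,Y_e^{1/p^\infty}]$. Taking
$\Lambda=(W/\pi^\ell)[Y_1^{1/p^\infty},\dots,Y_{n\ell}^{1/p^\infty}]$
as a universal example, we see that for $g\in W[X]$ the digits of
$g(x)$ are perfect polynomials in the digits of $x$, and that these
depend only on $g$. A suitable power of a perfect polynomial is a
polynomial. Hence maps given by perfect polynomials are Zariski
continuous and do not increase dimension, and the vanishing of a
perfect polynomial counts as one equation.

\subsection{Spaces of arcs}
Let $\Ar:=W[[t]]^n$ and $\Ar_{\ell,L}:=(W[t]/(\pi^\ell,t^L))^n$. Using
the digits of the coefficients as coordinates, we identify
$\Ar_{\ell,L}$ with $\A^{n\ell L}$. A {\em closed cylinder} of $\Ar$
is the preimage of a closed subset of some $\Ar_{\ell,L}$. The
truncation maps are coordinate projections, so its codimension and its
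irreducible components do not depend on the level $(\ell,L)$. All
dimension counts are made at a sufficiently high level.

A {\em cone} is a nonempty closed cylinder stable under
$x\mapsto[\lambda]x$ for all $\lambda\in k^*$. This map multiplies
every coordinate by $\lambda$. Thus a cone contains $0$, and its
irreducible components are cones. We write $\CC$ for the set of
irreducible cones.

For a form $h\in\breve K[X]$ and $x\in\Ar$, let
$\omega_x(h)\in\Z_{\ge0}\cup\{\infty\}$ be the least $i$ such that the
coefficient of $t^i$ in $h(x)$ is not in $W$. For $C\subset\Ar$ and a
finite set of forms $H$, let $\omega_C(H)$ be the minimum of
$\omega_x(h)$ over $x\in C$ and $h\in H$. If $\pi^\ell h\in W[X]$,
then $\omega_x(h)$ is the order in $t$ of $\pi^\ell h(x)$ modulo
$\pi^\ell$. So $\{x:\omega_x(h)\ge L\}$ is a cone defined by $\ell L$
equations. By homogeneity,
\begin{equation}\label{eq: homogeneity}
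\omega_{t^Lx}(h)=\omega_x(h)+L\deg h.
\end{equation}
If $h\notin W[X]$, then $h(z)\notin W$ for some $z\in W^n$, since $k$
is infinite. Every cone $C$ contains $t^L\Ar$ for large $L$, so
$\omega_C(h)<\infty$ for such $h$.

\begin{lemma}\label{lemma: fusion}
Let $C,C'\in\CC$ and let $G$ be a finite set of forms. There is
$C''\in\CC$ contained in $C\cap C'$ such that $\codim C''=\codim
C+\codim C'$ and
$$\omega_{C''}(h)\ge\omega_C(h)+\omega_{C'}(h)\quad\text{for all }h\in G.$$
\end{lemma}
\begin{proof}
We may discard the elements of $G$ that lie in $W[X]$. Put
$b_h:=\omega_C(h)$ and $b'_h:=\omega_{C'}(h)$. Choose $(\ell,L)$ so
that $C$ and $C'$ are defined at this level, and $\pi^\ell h\in W[X]$
and $b_h,b'_h\le L$ for all $h\in G$. Regard $C,C'$ as subsets of
$\Ar_{\ell,L}$, and the elements of $\Ar_{\ell,2L}$ as tuples of
polynomials of degree less than $2L$. Let
$$S:=\{(\lambda,x)\in k^*\times\Ar_{\ell,2L}:\ x(t)\bmod t^L\in C,\ \
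x(t+[\lambda])\bmod t^L\in C'\}.$$
For $\lambda\ne0$ the polynomials $t$ and $t-[\lambda]$ generate the
unit ideal. The Chinese remainder theorem therefore gives a bijection
$S\to k^*\times C\times C'$. Both this map and its inverse are given
by perfect polynomials in $\lambda$, $\lambda^{-1}$ and the
coordinates. Hence $S$ is irreducible of dimension $1+\dim C+\dim C'$.

The closure $\overline S$ of $S$ in $k\times\Ar_{\ell,2L}$ contains
$(0,0)$. So its fiber $S_0$ over $\lambda=0$ is a cone of pure
dimension $\dim C+\dim C'$, that is, of pure codimension $\codim
C+\codim C'$. The two conditions defining $S$ are closed, and hence
the cylinder over $S_0$ lies in $C\cap C'$.

On $S$, the polynomial $(\pi^\ell h)(x)\in(W/\pi^\ell)[t]$ is
divisible by $t^{b_h}$ and by $(t-[\lambda])^{b'_h}$, and thus by
their product. This product is monic, so divisibility by it is a
closed condition on $(\lambda,x)\in k\times\Ar_{\ell,2L}$. It follows
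that $(\pi^\ell h)(x)$ is divisible by $t^{b_h+b'_h}$ on $S_0$. Any
irreducible component of $S_0$ can be taken as $C''$.
\end{proof}

\begin{lemma}\label{lemma: division}
Let $C\in\CC$ and suppose that the image of $C$ in $\Ar_{\ell,L}$ has
codimension at least $c$. There is $C'\in\CC$ with $t^LC'\subset C$
and $\codim C'\le\codim C-c$.
\end{lemma}
\begin{proof}
The hypothesis persists if we increase $\ell$. So we may assume that
$C$ is defined at a level $(\ell,L')$ with $L'>L$. The fiber over $0$
of $C\to\Ar_{\ell,L}$ is nonempty, and hence has dimension at least
$$(n\ell L'-\codim C)-(n\ell L-c)=n\ell(L'-L)-(\codim C-c).$$
Division by $t^L$ identifies this fiber with a cone in
$\Ar_{\ell,L'-L}$. Let $C'$ be a component of maximal dimension.
\end{proof}

\subsubsection{Contact of an arc with a subvariety}
Fix $\ell$ and consider the rings
$$\mathsf V:=\bigcup_{e\ge0}k[[t^{1/p^e}]],\qquad
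\Lambda:=\bigcup_{e\ge0}(W/\pi^\ell)[[t^{1/p^e}]].$$
Here $\mathsf V=\Lambda/\pi\Lambda$ is a perfect valuation ring, so
Section \ref{subsec: digits} applies to $\Lambda$. Thus an arc
$x\in\Ar$ has a vector of digits $\underline x\in\mathsf V^{n\ell}$.
From $[t]=t$ and \eqref{eq: teichmuller} we obtain the following
properties, where $L\ge0$ is an integer.
\begin{itemize}
\item[(D1)] An element of $\Lambda$ is divisible by $t^L$ if and only
if all its digits are.
\item[(D2)] Two elements of $\Lambda$ whose digits agree modulo
$t^{p^\ell L}$ agree modulo $t^L$.
\item[(D3)] There is $e$, depending only on $\ell$, such that
$\underline x\in k[[t^{1/p^e}]]^{n\ell}$ for all $x\in\Ar$. Each
coefficient of $\underline x$ is a perfect polynomial in finitely many
coordinates of $x$.
\end{itemize}
For (D3), compute the digits one after another, lifting coefficient by
coefficient in \eqref{eq: teichmuller}.

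Let $\mathcal P_\ell$ be the coordinate ring of
$(W/\pi^\ell)^n=\A^{n\ell}$ and let $\mathcal P:=\bigcup_\ell\mathcal
P_\ell$. For $P\in\mathcal P$, let $\ord_xP$ be the order in $t$ of
$P(\underline x)$, and put $\ord_CP:=\inf_{x\in C}\ord_xP$. By (D3),
each set $\{x:\ord_xP\ge c\}$ is a closed cylinder.

\begin{lemma}\label{lemma: truncation}
Let $P_1,\dots,P_u\in\mathcal P_\ell$ define a nonempty variety
$Z\subset\A^{n\ell}$. There is $c>0$ such that, for every $L\ge1$, the
image in $\Ar_{\ell,L}$ of
$$\Sigma:=\{x\in\Ar:\ord_xP_i\ge cL\text{ for }1\le i\le u\}$$
has dimension at most $L\dim Z$.
\end{lemma}
\begin{proof}
Greenberg's theorem \cite{Greenberg66} states that, for a polynomial
system over a complete discrete valuation ring with uniformizer
$\varpi$, there is $c'$ such that every solution modulo $\varpi^{c'M}$
agrees modulo $\varpi^M$ with an exact solution, for all $M\ge1$. We
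apply it over the ring $k[[t^{1/p^e}]]$ of (D3) and use (D2). For a
suitable $c$, every $x\in\Sigma$ is then congruent modulo $t^L$ to
some $x'\in\Lambda^n$ whose digits form a point of $Z(\mathsf V)$.

Let $\Sigma_i$ be the image of $\Sigma$ in $\Ar_{\ell,i}$, a
constructible set. It suffices to show that the fibers of
$\Sigma_{i+1}\to\Sigma_i$ have dimension at most $\dim Z$ for $0\le
i<L$. Represent a point of $\Sigma_i$ by a tuple $x_0$ of polynomials
of degree less than $i$. The fiber is
$$\{z\in(W/\pi^\ell)^n:x_0+t^iz\in\Sigma_{i+1}\}.$$
For each $z$ in it there is $x'$ as above with $x'=x_0+t^iz'$ and
$z'\in z+t\Lambda^n$.

The digits of $z'$ are those of $x'-x_0$ divided by $t^i$. So they are
the values, at a point of $Z$, of perfect polynomials with
coefficients in the fraction field of $\mathsf V$ which do not depend
on $z$. Consequently, any $\dim Z+1$ of these digits satisfy a nonzero
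polynomial relation over that field which does not depend on $z$.
Scale it to have coefficients in $\mathsf V$, one of them a unit, and
reduce modulo the maximal ideal. The digits of $z'$ reduce to those of
$z$. Thus any $\dim Z+1$ coordinates satisfy a nonzero polynomial
relation on the fiber, as required.
\end{proof}

\section{On the existence of absolutely irreducible components of
bounded degree}\label{section: model}

In this section we prove Theorem \ref{th: model intro}. We attach to a
weighted system of forms an irreducible cylinder of $W^n$, its center,
and bound the codimension of the center by the weighted degree of the
system. Then we show that, unless the associated variety $Y$ is as in
the theorem, the center can be made smaller at a very small cost in
degree.

A {\em boundary} $\Delta$ is a finite list of pairs $(\gamma_i,H_i)$.
Here $\gamma_i\ge0$ is a real number and $H_i\subset K[X]$ is a finite
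set of forms of a common degree $e_i$, not contained in $\OO[X]$. Put
$$\deg\Delta:=\sum_i\gamma_ie_i,\qquad
a(C)=a_\Delta(C):=\codim C-\sum_i\gamma_i\,\omega_C(H_i)\quad(C\in\CC).$$
We call $\Delta$ {\em log canonical} if $a(C)\ge0$ for all $C\in\CC$.
The empty boundary is log canonical.

Fix a log canonical boundary $\Delta$. We shall use three properties
of $a$.
\begin{itemize}
\item[(A1)] If $C'\subset C$ are in $\CC$, then $a(C')\le a(C)+\codim
C'-\codim C$.
\item[(A2)] Given $C_1,\dots,C_u\in\CC$ and a finite set of forms $G$,
there is $C\in\CC$ contained in $\bigcap_iC_i$ with
$a(C)\le\sum_ia(C_i)$ and $\omega_C(G)\ge\sum_i\omega_{C_i}(G)$.
\item[(A3)] The image of $C\in\CC$ in $\Ar_{\ell,L}$ has codimension
at most $a(C)+L\deg\Delta$.
\end{itemize}
The first is clear and the second follows from Lemma \ref{lemma:
fusion}. For the third, let $c$ be the codimension of the image and
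take $C'$ as in Lemma \ref{lemma: division}. By \eqref{eq:
homogeneity}, $0\le a(C')\le a(C)-c+L\deg\Delta$.

The {\em threshold} of a finite set of forms $H\subset\breve K[X]$ is
$$\tau(H)=\tau_\Delta(H):=\inf\{a(C)/L:\ C\in\CC,\ L\in\Z_{\ge1},\
\omega_C(H)\ge L\}.$$
Applying (A2) to several copies of a cone which nearly attains the
infimum, we find $C_L\in\CC$ for $L\ge1$ such that
\begin{equation}\label{eq: sequence}
\omega_{C_L}(H)\ge L,\qquad a(C_L)=\tau(H)L+o(L)\quad(L\to\infty).
\end{equation}
Another application of (A2) gives $\tau(H\cup H')\le\tau(H)+\tau(H')$.
Taking a component of $\{x:\omega_x(h)\ge1\}$, we also see that
\begin{equation}\label{eq: trivial threshold}
\tau(h)\le\ell\quad\text{if }\pi^\ell h\in W[X].
\end{equation}

Fix once and for all a nonprincipal ultrafilter $\mathcal U$ on the
positive integers. A sequence $(C_L)_{L\ge1}$ in $\CC$ is {\em null}
if $\lim_{\mathcal U}a(C_L)/L=0$. Let
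$$\pp=\pp_\Delta:=\Big\{P\in\mathcal P:\ \lim_{\mathcal U}
\frac{\ord_{C_L}P}{L}>0\text{ for some null sequence }(C_L)\Big\}.$$
The {\em center} $Z=Z_\Delta$ of $\Delta$ is the set of common zeros
of $\pp$ in $W^n$.

\begin{proposition}\label{prop: center}
The center $Z$ is an irreducible cylinder with $\codim Z\le\deg\Delta$.
A form $h\in\breve K[X]$ maps $Z$ into $W$ if and only if $\tau(h)=0$.
\end{proposition}
\begin{proof}
The constant sequence $(\Ar)$ is null, so $0\in\pp$. By (A2), any
finite subset of $\pp$ is witnessed by a single null sequence. Hence
$\pp$ is an ideal, and clearly $1\notin\pp$. If $\ord_{C_L}(PQ)\ge
2\varepsilon L$, then $\ord_{C_L}P\ge\varepsilon L$ or
$\ord_{C_L}Q\ge\varepsilon L$, because $C_L$ is irreducible. As
$\mathcal U$ is an ultrafilter, it follows that $\pp$ is prime.

Let $P_1,\dots,P_u$ generate $\pp_\ell:=\pp\cap\mathcal P_\ell$.
Choose a null sequence and $\varepsilon>0$ such that
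$\ord_{C_L}P_i\ge\varepsilon L$ for all $i$ and $\mathcal U$--almost
all $L$. Let $c$ be the constant of Lemma \ref{lemma: truncation} and
put $L':=\lfloor\varepsilon L/c\rfloor$. For these $L$, the image of
$C_L$ in $\Ar_{\ell,L'}$ has codimension at least $L'\hgt\pp_\ell$. By
(A3),
$$L'\hgt\pp_\ell\le a(C_L)+L'\deg\Delta.$$
Dividing by $L'$ and passing to the limit gives
$\hgt\pp_\ell\le\deg\Delta$ for all $\ell$. Now $\pp_{\ell+1}$
contains the prime ideal $\pp_\ell\mathcal P_{\ell+1}$, which has the
same height as $\pp_\ell$. So these two ideals are equal for all large
$\ell$. This proves the first assertion, and shows that $\pp$ is the
ideal of all elements of $\mathcal P$ vanishing on $Z$.

Write $h=\pi^{-\ell}g$ with $g\in W[X]$ and $\ell\ge1$. Let
$g_0,\dots,g_{\ell-1}$ be the perfect polynomials giving the first
$\ell$ digits of $g$, and choose $e$ such that all $Q_l:=g_l^{p^e}$
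lie in $\mathcal P$. Then $h(Z)\subset W$ if and only if all $Q_l$ lie
in $\pp$. By (D1), $\omega_x(h)\ge L$ if and only if $\ord_xQ_l\ge
p^eL$ for all $l$. Thus $h(Z)\subset W$ if and only if
$\lim_{\mathcal U}\omega_{C_L}(h)/L>0$ for some null sequence. This
condition implies $\tau(h)=0$ by the definition of $\tau$, and the
converse follows from \eqref{eq: sequence}.
\end{proof}

Let $B_e$ be the $W$--module of homogeneous polynomials of degree $e$
of $\breve K[X]$ which map $Z$ into $W$. Put
$B=B_\Delta:=\bigoplus_{e\ge0}B_e$ and $R:=B/\pi B$.

\begin{corollary}\label{coro: lattice}
The graded ring $R$ is a domain. Each $B_e$ is a free $W$--module of
rank $\binom{e+n-1}{n-1}$ with a basis in $K[X]$.
\end{corollary}
\begin{proof}
For a form $h\in B$, the condition $h(z)\in\pi W$ is closed on $Z$. So
the first assertion follows from the irreducibility of $Z$.

The cylinder $Z$ contains a ball $z+\pi^\ell W^n$. If $h\in B_e$, then
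$h(z+\pi^\ell X)\in W[X]$. Hence $W[X]_e\subset
B_e\subset\pi^{-\ell e}W[X]_e$, and $B_e$ is free of the stated rank.

The automorphism $\sigma$ acts on $\Ar$ by raising all coordinates to
the $q$th power. It preserves $\CC$ and codimensions, and
$\omega_{\sigma x}(\sigma h)=\omega_x(h)$. Since the forms of $\Delta$
lie in $K[X]$, we get $\tau(\sigma h)=\tau(h)$, and thus $\sigma
B_e=B_e$. By Lang's theorem and successive approximation, $B_e$ has a
basis fixed by $\sigma$.
\end{proof}

\begin{lemma}\label{lemma: enlarge}
Let $H\subset K[X]$ be a finite set of forms of degree $e$, not
contained in $B_\Delta$. Let $\Delta'$ be obtained by adding the pair
$(\tau_\Delta(H),H)$ to $\Delta$. Then $\Delta'$ is log canonical, and
$$\deg\Delta'=\deg\Delta+e\,\tau_\Delta(H),\qquad H\subset B_{\Delta'},
\qquad Z_{\Delta'}\subsetneq Z_\Delta.$$
\end{lemma}
\begin{proof}
We have $a_{\Delta'}(C)=a_\Delta(C)-\tau_\Delta(H)\omega_C(H)\ge0$ by
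the definition of the threshold. The cones of \eqref{eq: sequence}
satisfy $a_{\Delta'}(C_L)=o(L)$. So $\tau_{\Delta'}(H)=0$ and
$H\subset B_{\Delta'}$. Since $0\le a_{\Delta'}\le a_\Delta$, null
sequences for $\Delta$ are null for $\Delta'$, whence
$Z_{\Delta'}\subset Z_\Delta$. The inclusion is strict because
$B_{\Delta'}\ne B_\Delta$.
\end{proof}

By Proposition \ref{prop: center}, $\tau(h/\pi)>0$ for each $h\in
B_e\setminus\pi B_e$. We need this to hold uniformly in $h$.

\begin{lemma}\label{lemma: uniform}
For every $e\ge1$ we have $\inf\{\tau(h/\pi):h\in B_e\setminus\pi
B_e\}>0$.
\end{lemma}
\begin{proof}
For $\varepsilon>0$, let $U_\varepsilon\subset R_e$ be spanned by the
classes of the $h\in B_e$ with $\tau(h/\pi)<\varepsilon$. For all
small $\varepsilon$ this is the same subspace $U$. Let $h\in B_e$ have
its class in $U$. For each small $\varepsilon$ we can write
$h=\sum_ic_ih_i+\pi h'$ with at most $\dim R_e$ terms in the sum,
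where $c_i\in W$, $h_i,h'\in B_e$ and $\tau(h_i/\pi)<\varepsilon$. By
subadditivity, $\tau(h/\pi)\le\varepsilon\dim R_e$. Hence
$\tau(h/\pi)=0$, that is, $h\in\pi B_e$. So $U=0$.
\end{proof}

From now on $n\ge2$, and we set
$$J:=n^{3n-2},\qquad\mu:=(n^3-n)J,\qquad N:=\binom{J+n-1}{n-1}.$$
Let $h_1,\dots,h_N\in K[X]$ be a basis of $B_J$. Let
$T=\bigoplus_iT_i$ be the subalgebra of $R$ generated by $T_1:=R_J$,
and let
$$Y=Y_\Delta:=\Proj T\subset\Pp^{N-1}.$$
By Corollary \ref{coro: lattice}, $Y$ is an absolutely irreducible
$\fq$--variety contained in no hyperplane. It is the closure of the
set of nonzero reductions of the vectors $(h_1(z),\dots,h_N(z))$ with
$z\in Z$. Since $\dim T_i\le\dim R_{iJ}=\binom{iJ+n-1}{n-1}$, its
dimension $r$ satisfies $1\le r\le n-1$, and $\deg Y\le J^{n-1}$ if
$r=n-1$.

The next two results treat complementary cases.

\begin{lemma}\label{lemma: degree}
Suppose that, at some nonsingular point $y\in Y$, every nonzero
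element of $T_1$ vanishes to order less than $\mu$. Then $r=n-1$ and
$\deg Y>\frac12J^{n-1}$.
\end{lemma}
\begin{proof}
Put $v:=n-1$. Dehomogenize at $y$, expand in local parameters, and
order the monomials first by total degree and then lexicographically.
Let $\Gamma\subset\Z_{\ge0}^r\subset\Z_{\ge0}^v$ be the set of
exponents of the least monomials of the nonzero elements of $T_1$.
Then $|\Gamma|=N$, and $\Gamma$ contains $0$ and the $r$ unit vectors.
By hypothesis, its convex hull $\Pi$ lies in the simplex
$\{\alpha_i\ge0,\ \sum_i\alpha_i\le\mu\}$.

The number of lattice points of a compact convex subset of $\mathbb
R^v$ is at most the sum of the volumes of its projections to the
coordinate subspaces of all dimensions \cite{Davenport51}. Therefore
$$\frac{J^v}{v!}\le N\le\vol_v\Pi+\sum_{i<v}\binom vi\frac{\mu^i}{i!}
\le\vol_v\Pi+\frac{2v\mu^{v-1}}{(v-1)!},$$
since each term of the sum is at most half the next one. Moreover,
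$$2v^2\mu^{v-1}<2n^{3n-4}J^{v-1}\le\tfrac12J^v.$$
Hence $v!\vol_v\Pi>\frac12J^v$, and in particular $r=v$.

The dimension of $T_i$ is at least the cardinality of the $i$--fold
sumset of $\Gamma$. As $\Gamma$ contains $0$ and generates $\Z^v$,
this cardinality is asymptotic to $i^v\vol_v\Pi$ by Khovanskii's
theorem \cite{Khovanskii92}. Thus $\deg Y\ge v!\vol_v\Pi$.
\end{proof}

\begin{proposition}\label{prop: cheap}
Suppose that, at every nonsingular point of $Y$, some nonzero element
of $T_1$ vanishes to order at least $\mu$. Then there is a finite set
$H\subset K[X]$ of forms of degree $J$, not contained in $B$, with
$\tau(H)\le r(r+1)/\mu$.
\end{proposition}
\begin{proof}
We begin with two algebraic identities. All tensor products are over
$k$. On the nonsingular locus of $Y$, consider the map of vector
bundles that sends an element of $T_1$ to its jet of order $\mu-1$. It
is defined over $\fq$, and by hypothesis it has a nonzero kernel at
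the generic point. Clearing denominators, we obtain a nonzero
bihomogeneous element
$$\Phi=\sum_\beta g_\beta\otimes u_\beta\in T\otimes T_1$$
which vanishes to order at least $\mu$ at the generic point of the
diagonal of $Y\times Y$. We may take all $g_\beta$ and $u_\beta$
defined over $\fq$, and each of these two families linearly
independent. Lift each $u_\beta$ to an $\OO$--linear combination
$\tilde u_\beta$ of $h_1,\dots,h_N$, and put $H:=\{\tilde
u_\beta/\pi\}_\beta$. Then $H\not\subset B$.

The local ring of $Y\times Y$ along the diagonal is regular of
dimension $r$. So there are bihomogeneous elements
$E_1,\dots,E_r,\Psi\in T\otimes T$, where the $E_i$ vanish on the
diagonal and $\Psi$ does not, such that
\begin{equation}\label{eq: first identity}
\Psi\Phi\in(E_1,\dots,E_r)^\mu.
\end{equation}

Let $U$ be the span of the $u_\beta$, and let $Y':=\Proj k[U]$, which
has dimension at most $r$. Consider the domain $A:=T^{\otimes(r+1)}$,
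with factors numbered $0,\dots,r$. Let $\Phi_i\in A\otimes U$ be the
copy of $\Phi$ with the $g_\beta$ placed in the $i$th factor. Let
$k_i$ be the algebraic closure of the field generated over $k$ by the
factors $0,\dots,i-1$. The coefficients of $\Phi_i$ are linearly
independent over $k_i$, so $\Phi_i$ vanishes at no point of $Y'(k_i)$.
In particular it vanishes on no component of
$Y'\cap\{\Phi_0=\cdots=\Phi_{i-1}=0\}$. Hence $\Phi_0,\dots,\Phi_r$
have no common zero on $Y'$. By the Nullstellensatz, there are
$\rho\ge1$ and a nonzero multihomogeneous $\Theta\in A$ such that
\begin{equation}\label{eq: second identity}
\Theta\otimes u_\beta^\rho\in\sum_{i=0}^r\Phi_i\cdot(A\otimes U^{\rho-1})
\quad\text{for all }\beta.
\end{equation}
Multiplying $\Theta$ and $\Psi$ by suitable elements, we may assume
that, for some $D\ge1$, we have $\Theta\in T_D^{\otimes(r+1)}$ and the
restriction of $\Psi$ to the diagonal is a nonzero element of $T_D$.

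Next we interpret these identities on arcs. Lift homogeneous
generators of the ideal of $Y$ to homogeneous polynomials
$Q_1,\dots,Q_u$ over $W$. The set
$$G:=\{h_1,\dots,h_N\}\cup\{Q_i(h_1,\dots,h_N)/\pi:1\le i\le u\}$$
lies in $B$, so $\tau(G)=0$. Let $L\to\infty$, and use \eqref{eq:
sequence} to choose $C\in\CC$ with $\omega_C(G)\ge L$ and $a(C)=o(L)$.
For $x\in C$, truncate each $h_\alpha(x)$ modulo $t^L$ and reduce it
modulo $\pi$. By the choice of $G$, this defines a $k$--algebra
homomorphism
$$\phi_x:T\to k[t]/(t^L).$$
If $g\in T$ is homogeneous of positive degree and $\tilde g\in
W[h_1,\dots,h_N]$ is a homogeneous lift, then for $0\le i\le L$,
\begin{equation}\label{eq: dictionary}
t^i\mid\phi_x(g)\quad\Longleftrightarrow\quad\omega_x(\tilde g/\pi)\ge i.
\end{equation}
The coefficients of $\phi_x(g)$ are perfect polynomials in $x$,
homogeneous for $x\mapsto[\lambda]x$. We write $\Phi(x,x')$ for the
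image of $\Phi$ under $g\otimes g'\mapsto\phi_x(g)\phi_{x'}(g')$, and
similarly for the other tensors.

We now choose an arc at which all nonzero elements of $T_D$ have small
order. Let $c_0>0$ be the infimum of Lemma \ref{lemma: uniform} for
$e=DJ$, and put
$$w:=\big\lfloor(a(C)+\dim T_D)/c_0\big\rfloor+1=o(L).$$
We claim that there is $x^*\in C$ such that
\begin{equation}\label{eq: generic arc}
t^w\nmid\phi_{x^*}(g)\quad\text{for all }g\in T_D\setminus\{0\}.
\end{equation}
Otherwise the closed set $\{(x,g)\in C\times\Pp(T_D):t^w\mid\phi_x(g)\}$
maps onto $C$. Then its fiber over some $g$ has a component
$C_g\in\CC$ of codimension less than $\dim T_D$ in $C$. By (A1) and
\eqref{eq: dictionary}, $\tau(\tilde g/\pi)\le(a(C)+\dim T_D)/w<c_0$.
This contradiction proves the claim.

Put $b:=\lfloor L/(\rho\mu)\rfloor$. The conditions $t^b\mid
E_i(x^*,x)$ for $1\le i\le r$ are $rb$ homogeneous equations on $x\in
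C$, and $x^*$ satisfies them. Let $C'\in\CC$ be a component of their
solution set containing $x^*$. By (A1),
$$a(C')\le a(C)+rb.$$
By \eqref{eq: first identity}, $t^{\mu b}$ divides
$\Psi(x^*,x)\Phi(x^*,x)$ for $x\in C'$. The condition
$t^w\nmid\Psi(x^*,x)$ is open on $C'$, and it holds at $x^*$ by
\eqref{eq: generic arc}. Therefore
\begin{equation}\label{eq: contact}
t^{\mu b-w}\mid\Phi(x^*,x)
\end{equation}
on a dense subset of $C'$, and hence on all of $C'$.

For $\lambda_0,\dots,\lambda_r\in k^*$, let $x_i$ and $C_i$ be the
images of $x^*$ and $C'$ under the substitution
$t\mapsto[\lambda_i]t$. This substitution preserves $\CC$,
codimensions and all the functions $\omega$. So $a(C_i)=a(C')$, the
map $\phi_x$ is defined for $x\in C_i$, and \eqref{eq: contact} holds
on $C_i$ with $x_i$ in place of $x^*$. By \eqref{eq: generic arc},
$\phi_{x^*}$ induces an injection
$$T_D^{\otimes(r+1)}\to k[t_0,\dots,t_r]/(t_0^w,\dots,t_r^w).$$
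Thus the image of $\Theta$ in $k[t_0,\dots,t_r]/(t_0^L,\dots,t_r^L)$
has a nonzero homogeneous component of degree less than $(r+1)w$. The
element $\Theta(x_0,\dots,x_r)$ is obtained from this image by setting
$t_i=\lambda_it$. For large $L$ we may therefore fix the $\lambda_i$
so that it has order less than $(r+1)w$.

By (A2) there is $C''\in\CC$ contained in $C_0\cap\cdots\cap C_r$ with
$$a(C'')\le(r+1)(a(C)+rb).$$
Let $x\in C''$ and let $\xi$ be the least order of the
$\phi_x(u_\beta)$. Suppose that $\xi<\mu b-(r+2)w$, and evaluate
\eqref{eq: second identity} at $(x_0,\dots,x_r,x)$. The right--hand
side is divisible by $t^M$, where $M:=\mu b-w+(\rho-1)\xi\le L$. For a
suitable $\beta$, the left--hand side has order less than
$(r+1)w+\rho\xi<M$. This is impossible. So \eqref{eq: dictionary}
gives $\omega_{C''}(H)\ge\mu b-(r+2)w$, and for large $L$
$$\tau(H)\le\frac{(r+1)(a(C)+rb)}{\mu b-(r+2)w}.$$
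As $a(C)$ and $w$ are $o(b)$, the right--hand side tends to
$r(r+1)/\mu$.
\end{proof}

We can now prove the main result of this section. In view of
Proposition \ref{prop: center}, Corollary \ref{coro: lattice} and the
description of $Y_\Delta$, it implies Theorem \ref{th: model intro}.

\begin{theorem}\label{th: model}
Let $F_1,\dots,F_m\in\OO[X]$ be forms of degrees $d_1,\dots,d_m$, let
$\ell_1,\dots,\ell_m$ be positive integers and put
$\kappa:=\sum_id_i\ell_i$. There is a log canonical boundary $\Delta$
such that $\pi^{-\ell_i}F_i\in B_\Delta$ for all $i$, and
$$\codim Z_\Delta\le\Big(1+\frac1n\Big)\kappa,\qquad\dim Y_\Delta=n-1,
\qquad\tfrac12J^{n-1}<\deg Y_\Delta\le J^{n-1}.$$
\end{theorem}
\begin{proof}
Start with the empty boundary. For $i=1,\dots,m$ in turn, apply Lemma
\ref{lemma: enlarge} to $\{\pi^{-\ell_i}F_i\}$, unless this form
already lies in $B$. The ring $B$ only grows in this process. By
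\eqref{eq: trivial threshold}, we obtain a log canonical boundary of
degree at most $\kappa$ with $\pi^{-\ell_i}F_i\in B$ for all $i$.

As long as the current boundary satisfies the hypothesis of
Proposition \ref{prop: cheap}, apply Lemma \ref{lemma: enlarge} to the
set $H$ given there. Each such step increases $\codim Z$ by at least
$1$, and increases the degree by at most
$$J\,\frac{n(n-1)}{\mu}=\frac1{n+1}.$$
After $u$ steps we have $u\le\codim Z$, so Proposition \ref{prop:
center} yields
$$\codim Z\le\kappa+\frac{u}{n+1}\le\kappa+\frac{\codim Z}{n+1}.$$
Hence $u\le\codim Z\le(1+\frac1n)\kappa$, and the process stops. The
last boundary satisfies the hypothesis of Lemma \ref{lemma: degree},
which gives the assertions about $Y_\Delta$.
\end{proof}

\section{Bounds for the existence of rational points}
\label{section: points}

We now find an $\fq$--rational point of $Y$ that lifts to $K$. The
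outcome is a theorem of Chevalley--Warning type for congruences, in
which the condition on $q$ does not depend on the moduli.

\begin{theorem}\label{th: congruences}
Let $n\ge2$ and $q\ge n^{13n^2}$. Let
$F_1,\dots,F_m\in\OO[X_1,\dots,X_n]$ be forms of degrees
$d_1,\dots,d_m\le n$ and let $\ell_1,\dots,\ell_m$ be positive
integers. There are an integer $j$ with
$$0\le j\le\frac{n+1}{n^2}\sum_{i=1}^md_i\ell_i$$
and $x\in\pi^j\OO^n\setminus\pi^{j+1}\OO^n$ such that
$F_i(x)\equiv0\pmod{\pi^{\ell_i}}$ for $1\le i\le m$.
\end{theorem}
\begin{proof}
Let $\Delta$ be given by Theorem \ref{th: model}, with associated $Z$,
$B$ and $Y$. Let $j$ be the largest integer with $Z\subset\pi^jW^n$.
Then $nj\le\codim Z$, which is the stated bound on $j$. All the forms
$\pi^{-j}X_\nu$ lie in $B_1$, and one of them, say $\pi^{-j}X_1$, is
not in $\pi B_1$. Since $R$ is a domain, we may choose the basis
$h_1,\dots,h_N\in K[X]$ of $B_J$ with $h_1=(\pi^{-j}X_1)^J$.

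Let $\mathcal Y:=\Proj\OO[h_1,\dots,h_N]\subset\Pp_{\OO}^{N-1}$. This
scheme is flat over $\OO$, and $\mathcal Y_W=\Proj W[h_1,\dots,h_N]$
is integral. The generic fiber of $\mathcal Y$ is the Veronese
embedding of $\Pp_K^{n-1}$, of degree $\delta:=J^{n-1}$. Its special
fiber has dimension $n-1$ and contains $Y$.

First we bound the locus of $Y$ where $\mathcal Y$ is not smooth.
Choose $w_0,\dots,w_n\in B_J$ with generic classes in $R_J$. They have
no common zero on the special fiber, so they define a finite morphism
$\psi:\mathcal Y_W\to\Pp_W^n$. By genericity, $\psi$ maps $Y$
birationally onto a hypersurface $\{\Xi_1=0\}\subset\Pp_k^n$, where
$\Xi_1$ is irreducible of degree $\deg Y>\delta/2$. The image of
$\psi$ is an integral hypersurface $\mathcal H=\{\Xi=0\}$, where $\Xi$
has coefficients in $W$ and nonzero reduction $\overline\Xi$.

The product of $\deg\Xi$ and the degree of $\mathcal Y_W\to\mathcal H$
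equals $\delta$. Since $\Xi_1$ divides $\overline\Xi$, we have
$\deg\Xi>\delta/2$. It follows that $\mathcal Y_W\to\mathcal H$ is
birational, that $\deg\Xi=\delta$, and that $\Xi_1^2$ does not divide
$\overline\Xi$. As $\Xi_1$ is irreducible over $k$, one of its partial
derivatives is nonzero. The corresponding partial derivative $\Xi'$ of
$\overline\Xi$ is then not divisible by $\Xi_1$.

If $y\in Y$ and $\Xi'(\psi(y))\ne0$, then $\mathcal H$ is smooth over
$W$, and hence normal, in a neighborhood of $\psi(y)$. The finite
birational morphism $\mathcal Y_W\to\mathcal H$ is an isomorphism over
this neighborhood. So $\mathcal Y$ is smooth over $\OO$ at $y$.

Now we count points. The affine variety $Y_1:=Y\cap\{h_1\ne0\}$ is
defined over $\fq$ and absolutely irreducible, of dimension $n-1$ and
degree at most $\delta$. By B\'ezout's theorem, its subvariety
$\{\Xi'\circ\psi=0\}$ is empty or has pure dimension $n-2$ and degree
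at most $\delta^2$. Since $\delta=n^{3n^2-5n+2}$, we have
$$q\ge n^{13(5n-2)/3}\delta^{13/3}\ge20\,n\,\delta^{13/3}.$$
By \eqref{eq: upper bound} and \eqref{eq: CM}, the number of points of
$Y_1(\fq)$ at which $\mathcal Y$ is smooth is at least
$$q^{n-1}\Big(1-\frac{\delta^2}{q^{1/2}}-\frac{5\delta^{13/3}}{q}
-\frac{\delta^2}{q}\Big)\ge
q^{n-1}\Big(1-\frac14-\frac14-\frac1{20}\Big)>0.$$

By Hensel's lemma, such a point lifts to an $\OO$--point of the chart
$\{h_1\ne0\}$ of $\mathcal Y$. This gives $x\in K^n$ with $x_1\ne0$
and $h_\alpha(x)/h_1(x)\in\OO$ for all $\alpha$. Scale $x$ so that
$x_1=\pi^j$. Then $h(x)\in W$ for every $h\in B_J$. If $g\in B_e$ with
$e\le J$, then $(\pi^{-j}X_1)^{J-e}g\in B_J$, so $g(x)\in W$ as well.
The theorem follows on applying this to $\pi^{-j}X_\nu$ and to
$\pi^{-\ell_i}F_i$.
\end{proof}

\begin{theorem}\label{th: main}
Let $n:=1+d_1^2+\cdots+d_m^2$ and assume that $q\ge n^{13n^2}$. Then
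any forms $F_1,\dots,F_m$ over $K$ of degrees $d_1,\dots,d_m$ in at
least $n$ variables have a nontrivial common zero over $K$.
\end{theorem}
\begin{proof}
After setting the extra variables equal to zero and clearing
denominators, we may assume that $F_i\in\OO[X_1,\dots,X_n]$. Let
$M\ge1$ and apply Theorem \ref{th: congruences} with $\ell_i:=d_iM$.
Then $\sum_id_i\ell_i=(n-1)M$, so $j\le(1-n^{-2})M$. The vector
$x^{(M)}:=\pi^{-j}x$ lies in $\OO^n\setminus\pi\OO^n$ and satisfies
$$F_i(x^{(M)})\equiv0\pmod{\pi^{d_i(M-j)}},\qquad M-j\ge M/n^2.$$
The set $\OO^n\setminus\pi\OO^n$ is compact, and any accumulation
point of the sequence $(x^{(M)})$ is a nontrivial common zero.
\end{proof}

\subsection{Hypersurfaces}
For a single form the bound takes a simpler shape. Since it involves
only the cardinality of the residue field, it also gives information
over every $p$--adic field.

\begin{corollary}\label{coro: hypersurfaces}
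Let $V$ be the projective hypersurface defined over $K$ by a form of
degree $d\ge2$ in more than $d^2$ variables.
\begin{enumerate}
\item If $q\ge d^{30d^4}$, then $V(K)\ne\emptyset$.
\item For any $q$, $V$ has a point over every unramified extension of
$K$ of degree at least $30\,d^4\log d/\log q$. In particular, $V$ has
a zero--cycle of degree one.
\end{enumerate}
\end{corollary}
\begin{proof}
For $d=2$ and $d=3$, Artin's conjecture holds over every $K$, by
theorems of Hasse and Lewis (see \cite{BeKe25}). The function
$13(1+d^{-2})^2\log(d^2+1)/\log d$ is decreasing and is less than $30$
at $d=4$. So $n^{13n^2}\le d^{30d^4}$ for $d\ge4$ and $n=d^2+1$, and
(1) follows from Theorem \ref{th: main}. For (2), apply (1) over the
unramified extension. Points over two extensions of consecutive
degrees give a zero--cycle of degree one.
\end{proof}

The last assertion is the property $C_2^0$, conjectured for $p$--adic
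fields by K. Kato and T. Kuzumaki \cite{KaKu86}. Corollary \ref{coro:
hypersurfaces} shows that extensions of degree polynomial in $d$
suffice for it.

We end with a comparison with earlier bounds. For $K=\Q_p$ and general
$d$, the logarithm of our bound is polynomial in $d$, whereas
\eqref{eq: Brown} is a tower of exponentials. For $m$ cubic forms over
$\Q_p$, R. Dietmann and T. Wooley \cite{DiWo26} show that more than
$30m^2$ variables suffice for every $p$. Theorem \ref{th: main} gives
the conjectured number $9m+1$ over any $K$ with $q\ge
(9m+1)^{13(9m+1)^2}$, which answers the question in \cite{HB10b}. On
the other hand, the condition $q>(2m)^m$ of \cite{HB10a} for $m$
quadratic forms, and the conditions $q>679$ and $q>7393$ of
\cite{BeKe25} for $d=7$ and $d=11$, remain much better than ours. We
do not know whether a bound polynomial in $d$ holds in general.

\begin{thebibliography}{99}

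\bibitem{AbEn05} I. Aberbach and F. Enescu, {\em The structure of
$F$--pure rings}, Math. Z. 250 (2005), 791--806.

\bibitem{Alemu85} Y. Alemu, {\em On zeros of forms over local fields},
Acta Arith. 45 (1985), 163--171.

\bibitem{AnSi95} U. Angehrn and Y.-T. Siu, {\em Effective freeness and
point separation for adjoint bundles}, Invent. Math. 122 (1995),
291--308.

\bibitem{AxKo65} J. Ax and S. Kochen, {\em Diophantine problems over
local fields I}, Amer. J. Math. 87 (1965), 605--630.

\bibitem{BeKe25} L. Beneish and C. Keyes, {\em Effective Bertini
theorems and zeros of $p$--adic forms of degrees 7 and 11},
arXiv:2508.20192.

\bibitem{Brown78} S. S. Brown, {\em Bounds on transfer principles for
algebraically closed and complete discretely valued fields}, Mem.
Amer. Math. Soc. 15 (1978), no. 204.

\bibitem{CaMa06} A. Cafure and G. Matera, {\em Improved explicit
estimates on the number of solutions of equations over a finite
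field}, Finite Fields Appl. 12 (2006), 155--185.

\bibitem{CT08} J.-L. Colliot-Th\'el\`ene, {\em Fibre sp\'eciale des
hypersurfaces de petit degr\'e}, C. R. Math. Acad. Sci. Paris 346
(2008), 63--65.

\bibitem{Davenport51} H. Davenport, {\em On a principle of Lipschitz},
J. London Math. Soc. 26 (1951), 179--183.

\bibitem{dFEM03} T. de Fernex, L. Ein and M. Musta\c t\u a, {\em
Bounds for log canonical thresholds with applications to birational
rigidity}, Math. Res. Lett. 10 (2003), 219--236.

\bibitem{Denef16} J. Denef, {\em Geometric proofs of theorems of
Ax--Kochen and Er\v sov}, Amer. J. Math. 138 (2016), 181--199.

\bibitem{Denef19} J. Denef, {\em Proof of a conjecture of
Colliot-Th\'el\`ene and a diophantine excision theorem}, Algebra
Number Theory 13 (2019), 1983--1996.

\bibitem{DeLo99} J. Denef and F. Loeser, {\em Germs of arcs on
singular algebraic varieties and motivic integration}, Invent. Math.
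135 (1999), 201--232.

\bibitem{DiWo26} R. Dietmann and T. D. Wooley, {\em Systems of cubic
forms: semistability, minimal models and local solubility},
arXiv:2612.43720.

\bibitem{GhLa02} S. Ghorpade and G. Lachaud, {\em \'Etale cohomology,
Lefschetz theorems and number of points of singular varieties over
finite fields}, Mosc. Math. J. 2 (2002), 589--631.

\bibitem{Greenberg66} M. J. Greenberg, {\em Rational points in
Henselian discrete valuation rings}, Publ. Math. IH\'ES 31 (1966),
59--64.

\bibitem{HB10a} D. R. Heath-Brown, {\em Zeros of systems of
$\mathfrak p$--adic quadratic forms}, Compos. Math. 146 (2010),
271--287.

\bibitem{HB10b} D. R. Heath-Brown, {\em Artin's conjecture on zeros of
$p$--adic forms}, arXiv:1002.3754.

\bibitem{Helmke97} S. Helmke, {\em On Fujita's conjecture}, Duke Math.
J. 88 (1997), 201--216.

\bibitem{Hooley91} C. Hooley, {\em On the number of points on a
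complete intersection over a finite field}, with an appendix by N.
Katz, J. Number Theory 38 (1991), 338--358.

\bibitem{KaKu86} K. Kato and T. Kuzumaki, {\em The dimension of fields
and algebraic $K$--theory}, J. Number Theory 24 (1986), 229--244.

\bibitem{Khovanskii92} A. G. Khovanskii, {\em Newton polyhedron,
Hilbert polynomial, and sums of finite sets}, Funct. Anal. Appl. 26
(1992), 276--281.

\bibitem{Kollar07} J. Koll\'ar, {\em A conjecture of Ax and
degenerations of Fano varieties}, Israel J. Math. 162 (2007),
235--251.

\bibitem{LaLe65} R. R. Laxton and D. J. Lewis, {\em Forms of degrees 7
and 11 over $\mathfrak p$--adic fields}, Proc. Sympos. Pure Math. 8,
Amer. Math. Soc., 1965, 16--21.

\bibitem{MaPePr16} G. Matera, M. P\'erez and M. Privitelli, {\em
Explicit estimates for the number of rational points of singular
complete intersections over a finite field}, J. Number Theory 158
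(2016), 54--72; arXiv:1412.7446.

\bibitem{Mustata02} M. Musta\c t\u a, {\em Singularities of pairs via
jet schemes}, J. Amer. Math. Soc. 15 (2002), 599--615.

\bibitem{Okounkov96} A. Okounkov, {\em Brunn--Minkowski inequality for
multiplicities}, Invent. Math. 125 (1996), 405--411.

\bibitem{Serre79} J.-P. Serre, {\em Local fields}, Grad. Texts in
Math. 67, Springer, 1979.

\bibitem{Terjanian66} G. Terjanian, {\em Un contre-exemple \`a une
conjecture d'Artin}, C. R. Acad. Sci. Paris S\'er. A--B 262 (1966),
A612.

\bibitem{Wooley08} T. D. Wooley, {\em Artin's conjecture for septic
and unidecic forms}, Acta Arith. 133 (2008), 25--35.

\bibitem{Zhu17} Z. Zhu, {\em Log canonical thresholds in positive
characteristic}, Math. Z. 287 (2017), 1235--1253.

\end{thebibliography}
\end{document}
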